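\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\hs}[1]{\lVert#1\rVert_{\mathrm{HS}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Imag}{Im}

\title{On the number of curves covered by a given curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Severi's theorem says that a complex curve of genus $g$ covers only finitely many curves of genus at least $2$, up to isomorphism. We show that their number is at most $\exp(O(g^{2/3}\log g))$. The best published bound is $\exp(O(g\log g))$. The number of such curves of any fixed genus is at most polynomial in $g$. We also show that, for some absolute $c>0$, a curve of genus $g$ admits at most $g^6$ inequivalent indecomposable maps of degree at most $g^c$. It follows that its function field has at most $\exp(O((\log g)^2))$ subfields of genus at least $g^{1-c/3}$. This last bound is optimal up to the constant, and has the order of Kani's lower bound from 1986.
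\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a curve of genus $g\ge 2$. Our curves are smooth, connected and projective over $\C$, and a \emph{cover} is a nonconstant morphism between them. Two covers $\phi\colon C\to D$ and $\phi'\colon C\to D'$ are \emph{equivalent} if they differ by an isomorphism $D\to D'$, that is, if they define the same subfield of $\C(C)$. A cover of degree at least $2$ is \emph{indecomposable} if this subfield is maximal. Kreso and Zieve \cite{KZ} study what the various factorizations of a cover into indecomposable covers have in common. We ask how many curves and maps can occur in such factorizations when only $C$ is fixed. By the theorem of de Franchis and Severi \cite{dF}, there are finitely many with target of genus at least $2$. Our main result is a subexponential bound for the number of targets. All implied constants are absolute.

\begin{theorem}\label{main}
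A curve of genus $g\ge 2$ covers at most $\exp(O(g^{2/3}\log g))$ isomorphism classes of curves of genus at least $2$.
\end{theorem}

This follows from the next result, by using part (1) for $h\le g^{1/3}$ and part (2) for $h>g^{1/3}$.

\begin{theorem}\label{bygenus}
Let $C$ be a curve of genus $g$, and let $2\le h\le g$.
\begin{enumerate}
\item The curves of genus $h$ covered by $C$ lie in at most $g^{9h^2}$ isomorphism classes.
\item The covers from $C$ to curves of genus $h$ lie in at most $h^{O(g/h)}$ equivalence classes.
\end{enumerate}
\end{theorem}

For targets of large genus we determine the true order of growth.

\begin{theorem}\label{sharp}
There is a constant $c\in(0,1)$ such that, for every curve $C$ of genus $g\ge 2$,
\begin{enumerate}
\item there are at most $g^6$ equivalence classes of indecomposable covers $C\to D$ of degree at most $g^c$;
\item there are at most $\exp(O((\log g)^2))$ equivalence classes of covers $C\to D$ in which $D$ has genus at least $g^{1-c/3}$.
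\end{enumerate}
The bound in \emph{(2)} is optimal up to the implied constant, even for the number of isomorphism classes of targets.
\end{theorem}

For covers of degree $2$, a polynomial bound as in (1) follows from Hurwitz's bound on the number of automorphisms of $C$. So (1) may be viewed as an analogue of Hurwitz's theorem for covers which need not be Galois.

Earlier work bounds the number of targets by bounding the number of covers. The first bound depending only on $g$ is due to Howard and Sommese \cite{HS}. Kani \cite{Kani} and Alzati--Pirola \cite{AP} obtained $\exp(O(g^2))$, and Tanabe \cite{T05} obtained $\exp(O(g\log g))$. The last bound was refined by Chamizo--Fuertes \cite{CF} and recently by Tanabe \cite{T26}, whose result is $O((27g/2)^{2g})$. In the other direction, Kani \cite{Kani} constructed curves with $\exp(c'(\log g)^2)$ inequivalent covers, for some $c'>0$.

We do not close the gap between this lower bound and Theorem~\ref{main}. Nor do we decide whether the number of maps from $C$ to one fixed curve of small genus is polynomial in $g$ (see \cite{Heier,NP}); in that case Theorem~\ref{bygenus}(2) is only exponential.

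The rest of the paper is arranged as follows. Sections~\ref{secisog} and \ref{secloop} prove the two parts of Theorem~\ref{bygenus}, using isogenies and a systolic inequality, respectively. Section~\ref{secsmall} deduces the upper bounds in Theorem~\ref{sharp} from a proposition about covers with little ramification, which is proved in Section~\ref{secbranch}. Section~\ref{seclower} gives the matching examples.

\section{Counting targets via isogenies}\label{secisog}

In this section we prove Theorem~\ref{bygenus}(1). We show that the Jacobian of every target is linked by a small isogeny to a member of a short list.

For a curve $D$ of genus $h$, let $\Omega(D)$ be the space of holomorphic $1$-forms, with the Hermitian norm $\norm{\omega}^2=\frac i2\int\omega\wedge\overline\omega$. Let $L(D)\subset\Omega(D)$ be the lattice of forms whose real parts have integer periods. It is isomorphic to $H^1(D,\Z)$ and has covolume $1$. The Hermitian space $\Omega(D)$ with its lattice determines the principally polarized Jacobian of $D$, and hence determines $D$ by Torelli's theorem.

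For a cover $\phi\colon C\to D$ of degree $d$, the pullback $\phi^*$ and the trace $\phi_*$ are adjoint, preserve the lattices, and have operator norm at most $\sqrt d$. Moreover $\phi^*\phi_*=dP_\phi$, where $P_\phi$ is the orthogonal projection of $\Omega(C)$ onto $\phi^*\Omega(D)$. If $h\ge2$ then Riemann--Hurwitz gives
\begin{equation}\label{RH}
d\le\frac{g-1}{h-1}\le\frac{2g}{h}.
\end{equation}

\begin{lemma}\label{list}
There is a list of at most $\binom gh$ covers $\phi_0\colon C\to D_0$ with targets of genus $h$, such that for every cover $\phi\colon C\to D$ with target of genus $h$, the map $\phi_{0*}\phi^*\colon\Omega(D)\to\Omega(D_0)$ is bijective for some $\phi_0$ in the list.
\end{lemma}

\begin{proof}
Each such $\phi$ determines the line $\bigwedge^h\phi^*\Omega(D)$ in the Hermitian space $\bigwedge^h\Omega(C)$, which has dimension $\binom gh$. The lines of $\phi$ and $\phi_0$ are orthogonal if and only if $\phi_{0*}\phi^*$ has determinant zero. So any maximal list of covers with pairwise orthogonal lines will do.
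\end{proof}

\begin{proof}[Proof of Theorem~\ref{bygenus}(1)]
Fix $\phi_0$ in the list, and let $\phi\colon C\to D$ be such that $u:=\phi_{0*}\phi^*$ is bijective. By \eqref{RH} we have $\norm u\le g-1$. Put $M:=u(L(D))$ and $e:=uu^*$. Since $\norm{\omega}^2=\langle e^{-1}u\omega,u\omega\rangle$ for $\omega\in\Omega(D)$, the pair $(M,e)$ determines $D$ up to isomorphism.

The lattice $M$ has index at most $\norm u^{2h}\le g^{2h}$ in $L(D_0)$. A lattice of rank $2h$ has fewer than $p^{2h}$ sublattices of prime index $p$, and hence at most $m^{2h}$ of index $m$. Thus there are at most $g^{2h(2h+1)}\le g^{5h^2}$ choices for $M$.

The operator $e$ is self-adjoint, preserves $L(D_0)$, and has norm at most $(g-1)^2$. A nonzero self-adjoint operator preserving $L(D_0)$ has norm at least $1$, since its characteristic polynomial on $L(D_0)$ has integer coefficients and a nonzero root. The self-adjoint operators form a real vector space of dimension $h^2$. Comparing volumes of balls, we find at most $(2(g-1)^2+1)^{h^2}\le g^{3h^2}$ choices for $e$. As $\binom gh\le g^{h^2}$, the result follows.
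\end{proof}

\section{Counting covers via short loops}\label{secloop}

In this section we prove Theorem~\ref{bygenus}(2). A cover is nearly determined by one differential pulled back from its target, and we find such a differential in a small set. From now on, curves of genus at least $2$ carry their metrics of curvature $-1$.

For an irreducible curve $Z\subset C\times C$, possibly singular, on which both projections $p_1,p_2$ are nonconstant, let $K_Z$ be the field of all $f\in\C(C)$ such that $f\circ p_1=f\circ p_2$ on $Z$. The subfield defined by a cover $C\to D$ is the intersection of the fields $K_Z$ over the components $Z$ of $C\times_DC$.

\begin{lemma}\label{oneform}
Let $\omega\in\Omega(C)$ be nonzero, and let $n\ge1$. Up to equivalence, there are at most $(8g^2)^{\log_2n}$ covers $\phi\colon C\to D$ of degree at most $n$ such that $D$ has genus at least $2$ and $\omega\in\phi^*\Omega(D)$.
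\end{lemma}

\begin{proof}
Write $\omega=\phi^*\theta$, and let $y\in D$ be a zero of $\theta$. Every component $Z$ of $C\times_DC$ contains a point $(x,x')$ lying over $y$, and $x,x'$ are zeros of $\omega$. Near this point, $Z$ satisfies the equation $\int_x^{p_1}\omega=\int_{x'}^{p_2}\omega$. In suitable coordinates this reads $z^a=z'^{\,a'}$, where $a-1$ is the order of $\omega$ at $x$, so it has at most $a$ analytic branches. One analytic branch determines $Z$. Hence $Z$ belongs to a set of at most $(4g-4)(2g-2)<8g^2$ curves which depends only on $\omega$.

Now intersect the fields $K_Z$ one at a time. Each step which changes the intersection at least doubles its index in $\C(C)$. So the subfield defined by $\phi$ is an intersection of at most $\log_2n$ of these fields.
\end{proof}

We use Gromov's systolic inequality \cite[2.C]{Gromov} (see also \cite[Thm.~1.2]{BPS}): a closed orientable Riemannian surface of genus $h\ge2$ and area $A$ contains a homologically nontrivial loop of length $O(\sqrt{A/h}\,\log h)$. A shortest such loop is simple, and hence nonseparating.

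\begin{lemma}\label{loop}
If $\phi\colon C\to D$ is a cover and $D$ has genus $h\ge2$, then $D$ contains a nonseparating simple closed curve which avoids the branch points and whose preimage in $C$ has length $O((g/h)\log h)$.
\end{lemma}

\begin{proof}
The pushforward of the area form of $C$ defines a conformal metric of area $4\pi(g-1)$ on the complement of the branch points. Choose small disjoint discs about the branch points whose boundaries have total length at most $1$. Modify the metric inside them to get a smooth metric on $D$ of area at most $4\pi g$. Gromov's inequality gives a nonseparating simple closed curve of length $O(\sqrt{g/h}\,\log h)$, which we may take transverse to the boundaries of the discs.

View this curve as a cycle modulo $2$, and replace its part inside each disc by a union of boundary arcs with the same endpoints. This preserves its homology class and adds at most $1$ to its length. The new cycle contains a nonseparating simple closed curve $\gamma$. By Cauchy--Schwarz, the length of $\phi^{-1}(\gamma)$ is at most $\sqrt{\deg\phi}$ times the length of $\gamma$. Now apply \eqref{RH}.
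\end{proof}

\begin{proof}[Proof of Theorem~\ref{bygenus}(2)]
Given $\phi$, orient the curve $\gamma$ from Lemma~\ref{loop}. The Poincar\'e dual of $\phi^{-1}(\gamma)$ is the pullback of the Poincar\'e dual of $\gamma$. So the homology class of $\phi^{-1}(\gamma)$ determines a nonzero element of $L(C)\cap\phi^*\Omega(D)$. By Lemma~\ref{oneform}, each homology class arises from at most $(8g^2)^{\log_2(2g/h)}$ inequivalent covers. This number is $h^{O(g/h)}$, as one sees by writing $\log g=\log h+\log(g/h)$.

It remains to count the homology classes. The set $\phi^{-1}(\gamma)$ consists of at most $2g/h$ simple closed curves. Each of these is contractible or homotopic to a primitive closed geodesic of no greater length. So the class is determined by a multiset of at most $2g/h$ oriented primitive closed geodesics, of total length at most $\ell_0=O((g/h)\log h)$.

The number of oriented primitive closed geodesics on $C$ of length at most $\ell$ is $O(ge^\ell)$ \cite[4.1.6 and 6.6.4]{Buser}. Hence $\sum_\alpha e^{-2\ell(\alpha)}=O(g)$, where $\alpha$ ranges over these geodesics and $\ell(\alpha)$ is the length. The number of our multisets is therefore at most
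\[
h^{2g/h}e^{2\ell_0}\prod_\alpha\bigl(1-h^{-1}e^{-2\ell(\alpha)}\bigr)^{-1}
\le h^{2g/h}e^{2\ell_0}e^{O(g/h)}=h^{O(g/h)}.\qedhere
\]
\end{proof}

\begin{remark}
The idea of recovering a cover from one pulled-back differential, by studying the zeros of that differential, is due to Tanabe \cite{T05}; see also \cite{NP}. The analogue of Lemma~\ref{oneform} in \cite{T26} gives $\binom{2g-2}{d}\binom{4g-4}{d}$ covers of degree $d$. Tanabe finds the differential by the geometry of numbers. Short loops were used to produce short vectors in Jacobians by Buser and Sarnak \cite{BS}.
\end{remark}

\section{Indecomposable covers of small degree}\label{secsmall}

In this section we prove the upper bounds in Theorem~\ref{sharp}, assuming one geometric proposition. We write $\hs{\cdot}$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{gram}
Let $\phi_i\colon C\to D_i$, for $1\le i\le g$, be inequivalent indecomposable covers of the same degree $d$, with targets of the same genus $h$. Let $Q$ be the average of the operators $Q_i:=dP_{\phi_i}-1$. Then $\hs Q\le\sqrt2\,d$. Moreover $\abs{g-dh}\le d\sqrt{2g}$, and each ramification divisor has degree at most $5d\sqrt g$.
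\end{lemma}

\begin{proof}
Let $Z_i$ be the effective divisor on $C\times C$ obtained by removing the diagonal from $C\times_{D_i}C$. It is a symmetric correspondence of bidegree $(d-1,d-1)$ which acts on $\Omega(C)$ as $Q_i$. If $i\ne j$ then $Z_i$ and $Z_j$ have no common component $Z$, since otherwise $K_Z$ would be a proper subfield containing two distinct maximal subfields. The trace formula for correspondences therefore gives
\[
0\le Z_i\cdot Z_j=2(d-1)^2-2\Tr(Q_iQ_j).
\]
Since also $\Tr(Q_i^2)\le gd^2$, we get $\hs Q^2\le d^2+(d-1)^2$. Hence $\abs{dh-g}=\abs{\Tr Q}\le d\sqrt{2g}$. Finally, each ramification divisor has degree $2(g-dh)+2d-2$.
\end{proof}

Thus the average of the $P_{\phi_i}$ is close to a scalar, so these projections cannot all nearly vanish on a large subspace. The next result says that they must do so if we choose the $\phi_i$ suitably from a large enough set.

\begin{prop}\label{key}
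Fix a sufficiently small $c>0$. Let $g$ be sufficiently large, put $\Lambda:=g^c$, and let $2\le d\le\Lambda$. Let $\mathcal F$ be a set of at least $g^4$ covers of degree $d$ from $C$ to curves of genus at least $2$, whose ramification divisors have degree at most $5d\sqrt g$. Then there are distinct $\phi_1,\dots,\phi_g\in\mathcal F$ and a linear map $E$ from $\Omega(C)$ to a Hilbert space such that
\[
\norm E\le2\sqrt d,\qquad \hs E\ge\Lambda^4,\qquad \hs{EP_{\phi_i}}^2\le1/d\quad(1\le i\le g).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{sharp}(1) and (2)]
Take $c<1/4$ as in Proposition~\ref{key}, and let $g$ be large. Suppose there are $g^4$ inequivalent indecomposable covers with the same degree $d\le\Lambda$ and the same target genus. By Lemma~\ref{gram} they satisfy the hypotheses of the proposition. Let $\phi_i$ and $E$ be as in its conclusion, and form $Q$ from these $\phi_i$. Since $1=\frac dg\sum_iP_{\phi_i}-Q$, we have
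\[
\hs E^2=\frac dg\sum_i\hs{EP_{\phi_i}}^2-\Tr(E^*EQ)\le1+\norm E\,\hs E\,\hs Q.
\]
Thus $\hs E\le1+3d^{3/2}<\Lambda^4$, a contradiction. Summing over degrees and target genera proves (1) for all $g$ beyond some $g_0$. We then decrease $c$ so that $g_0^c<2$, which makes (1) vacuous for $g\le g_0$.

For (2) we may assume that $g$ is large, by Theorem~\ref{bygenus}(2). If $D$ has genus $h\ge g^{1-c/3}$, then every cover $C\to D$ has degree at most $2g^{c/3}\le h^c$. It is therefore a composition of at most $\log_2g$ indecomposable covers, each having degree at most $h^c$ and source of genus between $h$ and $g$. Applying (1) at each step leaves at most $(g^6+1)^{\log_2g}$ equivalence classes.
\end{proof}

\begin{remark}
Intersection theory on $C\times C$ was applied to this counting problem in \cite{HS,Kani}. The bound on $\abs{g-dh}$ in Lemma~\ref{gram} is modeled on Weil's proof of the Riemann hypothesis for curves.
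\end{remark}

\section{Branches of covers with little ramification}\label{secbranch}

In this section we prove Proposition~\ref{key}. A cover in $\mathcal F$ is nearly a local isometry on most of $C$, and so are the local maps which interchange its sheets. We show that if two such maps nearly agree near one point then they nearly agree on a large region.

Write $C=\Gamma\backslash\Disc$, where $\Disc$ is the unit disc, and put
\[
\eta:=g^{-1/4},\qquad s:=\Lambda^{-10},\qquad R:=30\log\Lambda.
\]
The notation $a\lesssim b$, or $b\gtrsim a$, means that $a\le\Lambda^kb$ for an absolute constant $k$ which does not depend on $c$. Only finitely many such constants occur. We take $c$ small in terms of them, and then $g$ large. In particular, each quantity below which is $\lesssim g^{-1/8}$ is smaller than each which is $\gtrsim1$.

Let $r(x)$ be the injectivity radius of $C$ at $x$. We recall some standard facts \cite[\S4.1]{Buser}. The function $\log\sinh r$ is $1$-Lipschitz. For $\varepsilon\le1/2$, each component of $\{r<\varepsilon\}$ is an annulus about a closed geodesic, say of length $\ell$. It has a \emph{flat coordinate} $\zeta\in\C/\Z$, in which it is a strip $\abs{\Imag\zeta}<\text{const}$ with metric $\lambda\abs{d\zeta}$, where $\lambda=\ell/\cos(\ell\Imag\zeta)$. Here $r\le\lambda\le3r$, and $1/\lambda$ is a $1$-Lipschitz function of $\zeta$.

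Let $\mu$ be the measure $\sum_j\frac i2\omega_j\wedge\overline{\omega_j}$, where the $\omega_j$ form an orthonormal basis of $\Omega(C)$. By the mean value inequality, $\mu$ has density $\lesssim1$ wherever $r\gtrsim1$. Also $\mu(V)=O(1)$ for each component $V$ of $\{r<1/10\}$. Indeed, $\mu(V)$ is the squared Hilbert--Schmidt norm of restriction to $V$. This restriction factors through the surrounding component of $\{r<1/2\}$, which extends beyond $V$ by flat distance at least $1$ on each side. The forms $e^{2\pi in\zeta}d\zeta$ are orthogonal on both annuli, so $\mu(V)\le\sum_{n\in\Z}e^{-4\pi\abs n}$.

\begin{definition}
Let $\phi\in\mathcal F$. A \emph{branch} of $\phi$ at $x\in C$ is a germ $\sigma$ at $x$ of a holomorphic map to $C$ with $\phi\circ\sigma=\phi$. Put $w:=-\log\norm{d\phi}$, and let $W(x)$ be the maximum of $w$ on $\phi^{-1}(\phi(x))$. We say that $x$ is \emph{good} for $\phi$ if $W(x)\le\eta$.
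\end{definition}

The Schwarz lemma gives $w\ge0$. There are at most $d$ branches at any point. At a good point there are exactly $d$, and their values are the points of the fiber.

\begin{lemma}\label{good}
Let $x$ be good for $\phi$, and let $\tilde\sigma$ be a lift to $\Disc$ of a branch $\sigma$ at $x$, defined near a lift $\tilde x$ of $x$.
\begin{enumerate}
\item $\tilde\sigma$ extends to an injective holomorphic map on the ball $B(\tilde x,10R)$, where it lies within distance $\lesssim\eta$ of an isometry of $\Disc$.
\item The ratio of $\min(r(\sigma x),1)$ to $\min(r(x),1)$ lies between $1/(4d)$ and $4d$.
\end{enumerate}
Moreover, there is an absolute constant $K\ge1$ such that if $W(x)\le\eta/K$ then all points within distance $1$ of $x$ are good.
\end{lemma}

\begin{proof}
Let $F\colon\Disc\to\Disc$ be a lift of $\phi$, in coordinates centered at a point of the fiber, normalized so that $F(0)=0$ and $F'(0)>0$. The function $1-F(z)/z$ has nonnegative real part, and its value at $0$ lies in $[0,W(x)]$. Hence
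\[
\abs{F(z)-z}\le W(x)\,\frac{1+\abs z}{1-\abs z}.
\]
Up to isometries, $\tilde\sigma$ is the composition of one such map with the inverse of another. So (1) follows from Rouch\'e's theorem. Cauchy's estimate shows that $w=O(W(x))$ within distance $2$ of each point of the fiber, which gives the final assertion. It also shows that $\tilde\sigma$ is $2$-Lipschitz on $B(\tilde x,1)$.

For (2), suppose that $r(x)<1/(4d)$, and let $\gamma\in\Gamma$ move $\tilde x$ by $2r(x)$. The germs of $\tilde\sigma$ at $\tilde x,\gamma\tilde x,\dots,\gamma^d\tilde x$ descend to branches at $x$, two of which coincide. Thus $\tilde\sigma\gamma^k=\alpha\tilde\sigma$ for some $1\le k\le d$ and $\alpha\in\Gamma$, and $\alpha\ne1$ by injectivity. Hence $r(\sigma x)\le2d\,r(x)$. This gives the upper bound in (2), which is trivial if $r(x)\ge1/(4d)$. The lower bound follows by considering $\sigma^{-1}$.
\end{proof}

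Next we divide $C$ into cells, independently of $\phi$. A \emph{tube} is a component $U$ of $\{r<s\}$. We write $U^+$ for the component of $\{r<\Lambda^{-2}\}$ containing $U$; these larger annuli are disjoint. Choose a maximal $s/10$-separated subset of $\{r\ge s\}$, and call its elements \emph{vertices}. There are $O(g\Lambda^{20})$ of them. The \emph{disc} of a vertex is the closed ball of radius $s/10$ about it.

Join two vertices by a shortest geodesic whenever their discs meet. For each tube $U$ and each of its two boundary circles, choose a vertex whose disc meets that circle. We say that these two vertices are \emph{attached} to $U$, and join them by a path in $U^+$. This yields a connected graph. Partition $C$ into Borel sets $C_v$ indexed by the vertices, where $C_v$ consists of a subset of the disc of $v$, possibly together with a whole tube to which $v$ is attached. Then $\mu(C_v)\lesssim1$.

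Call $v$ \emph{clean} for $\phi$ if all points of its disc are good and, in case $v$ is attached to a tube $U$, all points of $U^+$ are good.

\begin{lemma}\label{clean}
For each $\phi\in\mathcal F$, the number of vertices which are not clean is $\lesssim g^{3/4}$.
\end{lemma}

\begin{proof}
Let $b\le5d\sqrt g$ be the degree of the ramification divisor. By Gauss--Bonnet, $\int_C(1-e^{-2w})=2\pi b$, so the set $\{w>\eta/K\}$ has area $O(b/\eta)$. The Jacobian of $\phi$ is at most $1$ everywhere, and at least $1/2$ outside this set. Hence the set $\mathcal B:=\{W>\eta/K\}$ has area $O(db/\eta)\lesssim g^{3/4}$. By Lemma~\ref{good}, $\mathcal B$ contains the unit ball about every point which is not good.

The open balls of radius $s/20$ about the vertices are disjoint and have area $\gtrsim1$. So only $\lesssim g^{3/4}$ discs contain a point which is not good. Likewise, if the boundary of $U^+$ contains such a point then $\mathcal B\cap U^+$ has area $\gtrsim1$, so this happens for $\lesssim g^{3/4}$ tubes. At most $db$ of the annuli $U^+$ meet a ramified fiber. On each remaining $U^+$ the function $W$ is subharmonic, since it is locally the maximum of the functions $w\circ\sigma$ and the curvature equation reads $\Delta w=1-e^{-2w}\ge0$. By the maximum principle, all points of this annulus are good.
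\end{proof}

Call a vertex \emph{slow} if the ball of radius $R$ about it in $C$ has area less than $\Lambda^{10}$, and \emph{fast} otherwise.

\begin{lemma}\label{trees}
The vertices can be partitioned into at most $g/\Lambda^9$ rooted trees, each with $\lesssim1$ vertices, in which every edge is either a geodesic of length at most $2R$ from the root to a child, or an edge of our graph from a vertex to a slow child.
\end{lemma}

\begin{proof}
Take as roots a maximal $2R$-separated set of fast vertices, or any one vertex if none is fast. By comparing areas, there are $O(g/\Lambda^{10})$ roots. Join every other fast vertex to a root by a geodesic of length at most $2R$. Since the graph is connected, we can then add the remaining vertices one at a time along its edges. In the resulting forest each vertex has $\lesssim1$ children.

As long as possible, choose a vertex which has at least $\Lambda^{30}$ descendants but none of whose children does, and cut it off together with its descendants. This happens $O(g/\Lambda^{10})$ times, and all the resulting trees have $\lesssim1$ vertices.
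\end{proof}

We now compare two covers $\phi,\phi'\in\mathcal F$. Let $x$ be good for both, and let $\sigma$ and $\tau$ be branches at $x$ of $\phi$ and $\phi'$, respectively. We call them \emph{$t$-close} at $x$ if they have lifts $\tilde\sigma,\tilde\tau$ which are within distance $t$ of each other on $B(\tilde x,1)$. In that case Lemma~\ref{good}(1) shows that
\begin{equation}\label{spread}
\operatorname{dist}(\tilde\sigma,\tilde\tau)\lesssim t+\eta\quad\text{on }B(\tilde x,10R).
\end{equation}
Repeated use of \eqref{spread} would lose a power of $\Lambda$ each time. The next lemma removes this loss, because its conclusion does not depend on $t$.

\begin{lemma}\label{reset}
Let $v$ be a slow vertex which is good for $\phi$ and $\phi'$. If $\sigma$ and $\tau$ are $t$-close at $v$ with $t\le g^{-1/8}$, then they are $t'$-close at $v$ with $t'\lesssim\eta$.
\end{lemma}

\begin{proof}
Take $\tilde v=0$, and let $A$ and $B$ be isometries approximating $\tilde\sigma$ and $\tilde\tau$. Let $S$ be the set of $\gamma\in\Gamma$ which move $0$ by at most $2R$ and satisfy $\tilde\sigma\gamma=\alpha\tilde\sigma$ and $\tilde\tau\gamma=\beta\tilde\tau$ on $B(0,8R)$ for some $\alpha,\beta\in\Gamma$.

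We claim that $S$ contains two elements which do not commute. At any point of $B(0,R)$, the germs of $\tilde\sigma$ and $\tilde\tau$ descend to a pair of branches. Among $d^2+1$ points of $B(0,R)$ with the same image in $C$, two give the same pair, and hence differ by an element of $S$. So the image of $B(0,R)$ in $\langle S\rangle\backslash\Disc$ maps at most $d^2$-to-one to $C$, and therefore has area less than $d^2\Lambda^{10}\le\Lambda^{12}$. In particular $\langle S\rangle\ne1$. If $\langle S\rangle$ were abelian then it would be cyclic, with an axis in $\Disc$. Consider the points reached from $0$ by moving forward at most $s$ along the curve equidistant from this axis, and then at most $R-1$ directly away from the axis. They form a subset of $B(0,R)$ of area at least $s\sinh(R-1)>\Lambda^{12}$, which embeds in $\langle S\rangle\backslash\Disc$ because $r(v)\ge s$. This contradiction proves the claim.

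Represent isometries by matrices in $\mathrm{SU}(1,1)$, and choose the sign of $M:=A^{-1}B$ so that $\norm{M-1}\lesssim t+\eta$. Let $\gamma\in S$, so that $\norm\gamma\lesssim1$. By \eqref{spread}, the points $\alpha\tilde\sigma(0)$ and $\beta\tilde\sigma(0)$ are at distance $\lesssim t+\eta$. Since $r(\sigma v)\gtrsim1$ by Lemma~\ref{good}(2), it follows that $\alpha=\beta$. Thus both $A^{-1}\alpha A$ and $B^{-1}\alpha B$ are within $\lesssim\eta$ of $\pm\gamma$. As $M$ is near $1$ the two signs agree, and we obtain
\[
\norm{M\gamma-\gamma M}\lesssim\eta\qquad(\gamma\in S).
\]

Let $\xi$ be the traceless part of $M$, so that $\norm{M-1}=O(\norm\xi)$. We may assume $\xi\ne0$. For every nonzero traceless $2\times2$ matrix $\xi$, the map $N\mapsto\xi N-N\xi$ has kernel $\C+\C\xi$. By compactness, its nonzero singular values are bounded below by an absolute positive multiple of $\norm\xi$. So each $\gamma\in S$ lies within $\lesssim\eta/\norm\xi$ of the commutative algebra $\C+\C\xi$. It follows that
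\[
\norm{\gamma_1\gamma_2\gamma_1^{-1}\gamma_2^{-1}-1}\lesssim\eta/\norm\xi\qquad(\gamma_1,\gamma_2\in S).
\]
By the claim, one of these commutators is a nontrivial element of $\Gamma$, and hence moves $0$ by at least $2s$. Therefore $\norm\xi\lesssim\eta$, which proves the lemma.
\end{proof}

Tubes can be arbitrarily long, so they need a separate argument.

\begin{lemma}\label{tube}
Let $v$ be attached to a tube $U$ and clean for $\phi$ and $\phi'$. Suppose that $\sigma$ and $\tau$ are $t$-close at $v$ with $t\le g^{-1/8}$. Then their continuations to the universal cover of $U^+$ map into the same component $V$ of $\{r<1/10\}$. In flat coordinates they are given by functions $F,G$ such that $\abs{F'}$ and $\abs{G'}$ lie between $1/(24d)$ and $24d$, and $\abs{F-G}\lesssim t+\eta$ wherever $r\le10s$. In particular, the continuations are $t'$-close at the other vertex attached to $U$, with $t'\lesssim t+\eta$.
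\end{lemma}

\begin{proof}
All points of $U^+$ are good, so the continuations exist. By Lemma~\ref{good}(2) their images lie in $\{r\le4/\Lambda\}$. Since $\sigma v$ and $\tau v$ are close, both images lie in one component $V$. The bounds on $F'$ and $G'$ follow from the same lemma, since $r\le\lambda\le3r$ and the branches distort hyperbolic lengths by a factor of at most $2$. We choose $F,G$ so that $\abs{F-G}\lesssim t$ on the hyperbolic unit ball about $\tilde v$.

Continuation around $U^+$ permutes the $d^2$ pairs of branches. So there is $1\le k\le d^2$ for which $F(\zeta+k)-F(\zeta)$ and $G(\zeta+k)-G(\zeta)$ are constant integers. These integers are equal, because $\tilde v+k$ lies within hyperbolic distance $6sk<1$ of $\tilde v$. Hence $F-G$ has period $k$, and its derivative is bounded by $48d$ on the strip. Its Fourier expansion shows that, at flat distance $\rho\ge k$ from the boundary, $F-G$ differs from its constant term by $\lesssim e^{-\rho/k}$. Where $r\le10s$ we have $\rho\ge1/(30s)-\Lambda^2\ge\Lambda^9$, so that $e^{-\rho/k}\le\eta$. Evaluating at $\tilde v$ shows that the constant term is $\lesssim t+\eta$. The last assertion holds because $r\le10s$ on the unit ball about either attached vertex.
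\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
For a tree $T$ from Lemma~\ref{trees}, let $C_T$ be the union of the cells $C_v$ with $v\in T$, and let $\pi_T$ denote restriction of forms to $C_T$. We regard $\pi_T$ as a map into the Hilbert space of square-integrable $(1,0)$-forms on $C_T$.

Fix $\phi\in\mathcal F$, with target of genus $h$. Then
\[
\sum_T\hs{\pi_T(1-P_\phi)}^2=g-h\ge\frac{g-1}2.
\]
Each term is at most $\mu(C_T)\lesssim1$. By Lemma~\ref{clean}, the trees containing a vertex which is not clean contribute $\lesssim g^{3/4}$. So there is a tree $T$, all of whose vertices are clean, whose term is at least $\Lambda^8$.

Continue a branch at the root of $T$ along the edges to each vertex $v$, and from there over $C_v$. To do this we cut each tube along a segment joining its boundary circles, and fix a lift of the cut tube, independently of $\phi$. We obtain a piecewise holomorphic map $\sigma\colon C_T\to C$ with $\phi\circ\sigma=\phi$. Put $E_\sigma\omega:=\pi_T\omega-\sigma^*\omega$. Since $\sigma$ is at most $d$-to-one, we have $\norm{E_\sigma}\le1+\sqrt d\le2\sqrt d$. The $d$ maps $\sigma$ yield all the branches at each point of $C_T$, so the average of the $E_\sigma$ is $\pi_T(1-P_\phi)$. We may therefore choose $\sigma$ with $\hs{E_\sigma}\ge\Lambda^4$.

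At the root of $T$, the branch $\sigma$ is approximated by an isometry. Up to $\Gamma$, this isometry is specified by a unit tangent vector at a point of $C$ where $r\gtrsim1$. The set of such vectors can be covered by $\lesssim g\eta^{-3}$ sets of diameter $\eta$, and hence by at most $g^2$ such sets. Label $\phi$ by its tree $T$ and by a set containing its vector. There are at most $g^3$ labels, so some $g$ covers $\phi_1,\dots,\phi_g$ have the same label. Let $\sigma_1,\dots,\sigma_g\colon C_T\to C$ be their chosen maps, and put $E:=E_{\sigma_1}$. It remains to bound $\hs{EP_{\phi_i}}$.

The maps $\sigma_1$ and $\sigma_i$ are $t$-close at every vertex of $T$, with $t\lesssim\eta$. At the root this holds by the choice of label. At a child joined to the root by a geodesic it follows from \eqref{spread}. Every other vertex is slow. There we argue by induction: \eqref{spread} or Lemma~\ref{tube} carries closeness from the parent with $t\le g^{-1/8}$, and then Lemma~\ref{reset} restores $t\lesssim\eta$ with a fixed exponent.

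Let $N_v$ be the ball of radius $2$ about the value at $v$ of the continued branch $\sigma_1$, together with the annulus $V$ of Lemma~\ref{tube} if $C_v$ contains a tube. Then $\mu(N_v)\lesssim1$. For every $\omega\in\Omega(C)$ we have
\begin{equation}\label{cauchy}
\int_{C_v}\abs{\sigma_i^*\omega-\sigma_1^*\omega}^2\lesssim\eta^2\int_{N_v}\abs\omega^2.
\end{equation}
On the disc of $v$ this follows from Cauchy's estimates, since $r\gtrsim1$ near its image. On a tube, write $\omega=f(\zeta)\,d\zeta$ on $V$, and let $F,G$ represent $\sigma_1,\sigma_i$. By Lemma~\ref{tube} and Cauchy's estimates, $\abs{f(G)G'-f(F)F'}^2$ at $\zeta$ is $\lesssim\eta^2$ times the integral of $\abs f^2$ over the flat unit disc about $F(\zeta)$. Integrating gives \eqref{cauchy}, because $\abs{F'}\gtrsim1$ and $\sigma_1$ is at most $d$-to-one.

If $\omega$ is in the image of $P_{\phi_i}$ then $\sigma_i^*\omega=\pi_T\omega$, so that $E\omega=\sigma_i^*\omega-\sigma_1^*\omega$. Summing \eqref{cauchy} over $v\in T$ and over an orthonormal basis of this image yields
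\[
\hs{EP_{\phi_i}}^2\lesssim\eta^2\sum_{v\in T}\mu(N_v)\lesssim\eta^2.
\]
Hence $\hs{EP_{\phi_i}}^2\le1/d$, as required.
\end{proof}

\section{Curves which cover many curves}\label{seclower}

In this section we prove the optimality assertion in Theorem~\ref{sharp}. A lower bound of this order is due to Kani \cite{Kani}. We give an argument because we also need to control the genera of the targets.

\begin{prop}
For each $\varepsilon\in(0,1)$ there are $\delta>0$ and curves of arbitrarily large genus $g$ which cover at least $\exp(\delta(\log g)^2)$ pairwise nonisomorphic curves of genus at least $g^{1-\varepsilon}$.
\end{prop}

\begin{proof}
Let $f_1,\dots,f_k\in\C[x]$ be monic quartics whose $4k$ roots are algebraically independent over $\mathbb Q$. The curve $C$ with function field $\C(x,\sqrt{f_1},\dots,\sqrt{f_k})$ has genus $g=2^k(k-1)+1$. Identify $\mathbb F_2^k$ with the set of subsets of $\{1,\dots,k\}$, and for nonempty $I$ let $H_I$ be the curve $y^2=\prod_{i\in I}f_i(x)$.

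For a subspace $S\subseteq\mathbb F_2^k$ of dimension $m$, the function fields of the $H_I$ with $I\in S\setminus\{0\}$ generate the function field of a curve $D_S$ covered by $C$. Its genus is at least $2^m(m-1)+1$, and its Jacobian is isogenous to the product of the Jacobians of these $H_I$. If $m=k-\lfloor\varepsilon k/2\rfloor$ and $k$ is large, then this genus exceeds $g^{1-\varepsilon}$. There are at least $2^{m(k-m)}$ choices of $S$, so it suffices to show that $D_S$ determines $S$.

Zarhin \cite{Zarhin} showed that, in characteristic zero, the Jacobian of $y^2=f(x)$ has endomorphism ring $\Z$ if $f$ has degree $n\ge5$ and Galois group $S_n$. Hence the Jacobian of each $H_I$ is simple, this being clear when $\abs I=1$. Suppose that $H_I$ and $H_J$ have isogenous Jacobians, with $j\in J\setminus I$. Automorphisms of $\C$ fixing the roots of all $f_i$ with $i\ne j$ fix $H_I$, and carry $H_J$ to uncountably many nonisomorphic curves. But by Torelli's theorem only countably many curves have Jacobian in a given isogeny class. So the Jacobians of the $H_I$ are pairwise nonisogenous, and the Jacobian of $D_S$ determines $S$.
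\end{proof}

\end{document}
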